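\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\title[Unirationality of quartics over large fields]{On Unirationality of Quartics over $p$-adic and Other Large Fields}
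\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth quartic hypersurface of dimension at least five over a $p$-adic field is unirational as soon as it has a rational point. This covers every dimension in which the general quartic is known to be unirational over $\CC$. The proof uses no linear spaces on the quartic. It rests on a two-dimensional version of a theorem of Yanchevski\u{\i} and Koll\'ar: over a large field of characteristic zero, a quadric bundle of relative dimension at least three over the plane is unirational if it has a smooth rational point.
\end{abstract}

\maketitle

\section{Introduction}

A smooth cubic hypersurface of dimension at least two is unirational over its ground field if and only if it has a rational point (B.\,Segre, Yu.\,Manin, J.\,Koll\'ar, see \cite{KoCubic}). It is natural to ask for the same criterion for quartics. Over $\CC$ the general quartic in $\PP^n$ is unirational for $n\ge 6$ by a theorem of U.\,Morin \cite{Morin}, while the cases $n=4,5$ are open. So at present $n\ge 6$ is the largest range in which one can hope for such a criterion.

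Throughout, $\kk$ is a field of characteristic zero, and varieties are geometrically integral. A variety is {\it $\kk$-unirational} if it is dominated by a projective space over $\kk$. We call a variety {\it rationally connected} if a smooth projective model of it is rationally connected over $\overline\kk$.

\begin{definition}[\cite{Pop}]
The field $\kk$ is {\it large} if the $\kk$-points are Zariski dense on every $\kk$-variety having a smooth $\kk$-point.
\end{definition}

Finite extensions of $\QQ_p$, the field $\RR$, fields of Laurent series and pseudo algebraically closed fields are large.

The published criteria for $\kk$-unirationality of a smooth quartic ask for a special subvariety defined over $\kk$. J.\,Harris, B.\,Mazur and R.\,Pandharipande \cite{HMP} use a linear space of large dimension, and they note the lack of examples without lines. A.\,Massarenti \cite{Mas} shows that a plane is enough. N.\,Zak \cite{Zak} uses a double quadric threefold instead, and obtains unirational real quartics in $\PP^n$, $n\ge 8$, without real lines. Morin's theorem can also be proved without linear spaces \cite{CM}. One restricts the second fundamental form of the quartic, which has rank $n-1\ge 5$, to a rational surface and finds a zero of it by the Tsen--Lang theorem. The last step fails over a $p$-adic field $\kk$, because a quadratic form over $\kk(s,t)$ is guaranteed to have a zero only when its rank is at least $17$ (D.\,Leep \cite{Leep}).

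We show that over $p$-adic fields the criterion nevertheless holds in the whole of Morin's range, and for every smooth quartic.

\begin{theorem}\label{main}
Let $\kk$ be a large field and let $n\ge 6$. Assume that every quadratic form in $n-1$ variables over $\kk$ is isotropic, as is the case for a finite extension of $\QQ_p$. Then a smooth quartic $X\subset\PP^n$ is $\kk$-unirational if and only if $X(\kk)\ne\varnothing$.
\end{theorem}

The Tsen--Lang theorem is replaced by the following statement, which holds over all large fields and puts no restriction on the discriminant.

\begin{theorem}\label{bundle}
Let $\kk$ be a large field, and let $Y\to\PP^2$ be a dominant morphism of $\kk$-varieties whose generic fibre is a smooth quadric of dimension at least three. If $Y$ has a smooth $\kk$-point, then there is a dominant map $\Aff^2\dashrightarrow\PP^2$ over $\kk$ such that the pull-back of $Y$ has a rational section. In particular, $Y$ is $\kk$-unirational.
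\end{theorem}

For bundles over $\PP^1$ the corresponding result is due to V.\,Yanchevski\u{\i} \cite{Yan} (conic bundles over $p$-adic fields) and to Koll\'ar \cite{KoLocal}. Results over other fields, for discriminants of small degree, can be found in \cite{MasQ}. Koll\'ar's method produces rational curves over $\kk$, whereas we need a rational surface. We obtain it as a rational curve in a rationally connected space of sections, an idea which comes from the work of A.\,J.\,de Jong, X.\,He and J.\,Starr \cite{dJHS}.

As a by-product, we lower the bound $n\ge 8$ of \cite{Zak}.

\begin{theorem}\label{ex}
For every $n\ge 5$ there is a smooth $\QQ$-unirational quartic in $\PP^n$ which contains no real line.
\end{theorem}

We do not decide whether general quartic threefolds and fourfolds are unirational, and Theorem \ref{main} does not apply to number fields (see Remark \ref{limits}).

In Section \ref{line} we prove Proposition \ref{sections}, which says that the spaces of sections of large degree of a quadric threefold bundle over $\PP^1$ are irreducible and unirational. In Section \ref{plane} we let the line vary in a family of rational plane curves and deduce Theorem \ref{bundle}. In Section \ref{quartics} we apply it to the bundle of asymptotic lines of a quartic. This gives Proposition \ref{flex}, valid over every large field, and Theorem \ref{main}. Section \ref{examples} contains quartics without lines and the proof of Theorem \ref{ex}.

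\section{Sections of Quadric Bundles over a Line}\label{line}

A collection $a=(a_1,\dots,a_5)$ of nonzero binary forms over a field $K$ is called {\it admissible} if the degrees $d_i=\deg a_i$ all have the same parity, each $a_i$ has simple roots, and no three of the $a_i$ have a common root. For an integer $m\equiv d_i \pmod 2$ put
$$
m_i=\frac{m-d_i}{2},\qquad V_m=\bigoplus_{i=1}^5\OO_{\PP^1}(m_i),\qquad R_m=h^0(V_m).
$$
The bundle $V_m$ carries the forms $Q(x)=\sum a_ix_i^2$ and $b(x,x')=\sum a_ix_ix_i'$ with values in $\OO(m)$. Let
$$
\Sigma_m(a)=\{x\in H^0(V_m): Q(x)=0\}.
$$
This set is given by $m+1$ equations, so its components have dimension at least $R_m-m-1$.

We call $x\in\Sigma_m(a)$ {\it regular} if $b(x,\cdot):V_m\to\OO(m)$ is a surjection of sheaves. Such an $x$ defines a section of the quadric bundle $\{Q=0\}$ which meets every fibre at a smooth point, and every section with this property arises in this way for some $m$. If $x^\perp$ denotes the kernel of $b(x,\cdot)$, the normal bundle of the section is $x^\perp/\OO x$. We call $x$ {\it very free} if it is regular and $x^\perp/\OO x$ is ample. In this case $H^1(x^\perp)=0$, so the differential of $Q:H^0(V_m)\to H^0(\OO(m))$ at $x$ is surjective.

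\begin{prop}\label{sections}
Let $a$ be an admissible collection over a field $K$ of characteristic zero.
\begin{enumerate}
\item For all sufficiently large $m$ the set $\Sigma_m(a)$ is irreducible and unirational over $\overline K$, and it contains very free points.
\item If $\Sigma_{m'}(a)$ has a regular $K$-point for some $m'$, then $\Sigma_m(a)$ has a very free $K$-point for arbitrarily large $m$.
\end{enumerate}
\end{prop}

\begin{proof}
We establish irreducibility by counting points over finite fields, as is done for rational curves on hypersurfaces in \cite{BV}. Put $d=d_1+\dots+d_5$.

\begin{lemma}\label{irr}
If $m\ge 3d$, then $\Sigma_m(a)$ is geometrically irreducible of dimension $R_m-m-1$.
\end{lemma}

\begin{proof}
Admissibility is an open condition and the conclusion is a constructible one. After spreading out we may therefore assume that $a$ is defined over a finite field of odd characteristic. Let $\FF$ be a finite extension of this field, with $\kappa$ elements, and let $\psi$ be a nontrivial additive character of $\FF$. Then
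$$
\#\Sigma_m(a)(\FF)=\kappa^{-m-1}\sum_{\lambda}\sum_{x}\psi\bigl(\lambda(Q(x))\bigr),
$$
where $\lambda$ runs over the linear functionals on $H^0(\OO(m))$ and $x$ runs over $H^0(V_m)$. The inner sum is a Gauss sum of absolute value $\kappa^{R_m-r(\lambda)/2}$, where $r(\lambda)$ is the rank of $\lambda\circ Q$.

Let $\lambda\ne 0$. Choose a nonzero form $g$ over $\FF$ of the least possible degree $\delta$ such that $\lambda$ vanishes on all multiples of $g$ of degree $m$. This requirement consists of $m-\delta+1$ linear conditions on $\delta+1$ coefficients, so $1\le\delta\le m/2+1$. Let $A$ be the coordinate ring of the finite scheme $\{g=0\}$, and trivialize $\OO(1)$ on this scheme. Then $\lambda$ descends to a functional on $A$. By the minimality of $\delta$ its kernel contains no nonzero ideal, so the pairing $\lambda(xx')$ on $A$ is nondegenerate. Hence the form $\lambda(a_ix^2)$ on $A$ has rank $\delta-\deg\gcd(a_i,g)$.

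The forms of degree $m_i$ map onto a subspace of $A$ of codimension
$$
e_i=\max(0,\delta-m_i-1)\le d_i/2,
$$
and restriction to this subspace lowers the rank by at most $2e_i$. Let $c$ be the number of distinct common roots of $g$ and $a_1\cdots a_5$. By admissibility $\sum\deg\gcd(a_i,g)\le 2c$. Therefore
$$
r(\lambda)\ge 5\delta-2c-2\sum e_i.
$$
If all $e_i$ vanish, then $\delta-2\sum e_i=\delta\ge 1$. Otherwise $\delta>\min m_i\ge d\ge 2\sum e_i$. In both cases
$$
r(\lambda)\ge 2(2\delta-c)+1.
$$
For given $\delta$ and $c$ there are $O(\kappa^{\delta-c})$ forms $g$ up to a scalar, and each of them accounts for at most $\kappa^\delta$ functionals. Summing over $\delta$ and $c$ we get
$$
\#\Sigma_m(a)(\FF)=\kappa^{R_m-m-1}\bigl(1+O(\kappa^{-1/2})\bigr),
$$
with a constant independent of $\FF$. By the Lang--Weil estimate $\Sigma_m(a)$ has exactly one geometric component of dimension $R_m-m-1$ and none of larger dimension. We have already seen that it has none of smaller dimension.
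\end{proof}

Next we construct sections of large degree by projecting from a given one. Let $s\in\Sigma_{m'}(a)$ be regular, let $m=m'+2j$ with $j$ large, and put $N=m'+j$. The section $s$ defines a subbundle $\OO(j)\subset V_m$. Let $W=V_m/\OO(j)$. The form $b(s,\cdot)$ induces a surjection $y:W\to\OO(N)$. Its kernel $W_0=(s^\perp/\OO s)(j)$ has rank three, and the bundle $E=W_0(-N)$ does not depend on $j$.

If $t\in\PP^1$ is not a root of $a_1\cdots a_5$, then $Q$ induces a nondegenerate form on the fibre of $W_0$ at $t$. Let $T$ be the surface of pairs $(t,\ell)$, where $\ell$ is an isotropic line in such a fibre. It is a conic bundle over an open subset of $\PP^1$, so it is geometrically rational. It does not depend on $j$.

Consider a collection $z=((t_1,\ell_1),\dots,(t_N,\ell_N))\in T^N$ with distinct $t_i$. Let $\GG_z\subset W$ be the sheaf of sections $w$ such that $w(t_i)\in\ell_i$ for all $i$, and let $\GG_z^0=\GG_z\cap W_0$. The map $y$ gives an exact sequence
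\begin{equation}\label{seq}
0\to\GG^0_z\to\GG_z\to\OO(N)\bigl(-\textstyle\sum t_i\bigr)\cong\OO\to 0.
\end{equation}

\begin{lemma}\label{constr}
Let $N\ge\dim\Hom(E,\OO)$ and let $z\in T^N$ be general. Then $H^1(\GG_z)=0$, and a general $w\in H^0(\GG_z)$ is the image of a unique $x\in\Sigma_m(a)$. This $x$ is very free and determines $z$ up to order.
\end{lemma}

\begin{proof}
The sheaf $\GG^0_z$ contains $W_0(-\sum t_i)\cong E$. A homomorphism $\phi:E\to\OO$ extends to $\GG^0_z$ if and only if $\phi(t_i)$ vanishes on $\ell_i$ for all $i$; here we identify lines in the fibres of $E$ and of $W_0$. A smooth conic spans its plane, so a nonzero $\phi$ does not vanish on $\ell$ for a general $(t,\ell)\in T$. Choosing the points one at a time, we get $\Hom(\GG_z^0,\OO)=0$ for general $z$. This means that $\GG^0_z$ is ample. By \eqref{seq} the bundle $\GG_z$ is globally generated and $H^1(\GG_z)=0$.

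Thus a general $w\in H^0(\GG_z)$ satisfies $y(w)\ne0$ and $w(t_i)\ne 0$ for all $i$. The zeros of $y(w)$ are exactly the $t_i$, and they are simple. For a local lift $\widetilde w$ of $w$ to $V_m$ put
$$
x=\widetilde w-\frac{Q(\widetilde w)}{2y(w)}\,s.
$$
This is the only isotropic lift of $w$ at the generic point, so it does not depend on $\widetilde w$. It has no poles, because $Q(\widetilde w)$ vanishes at the $t_i$. Hence $x\in\Sigma_m(a)$. From $x$ we recover $w$, then the points $t_i$, and then the lines $\ell_i$.

Away from the $t_i$ we have $b(x,s)=y(w)\neq0$. At $t_i$ the form $b$ is nondegenerate and $x(t_i)\ne0$. So $x$ is regular. Let $v$ be a local section of $\GG^0_z$ with a lift $\widetilde v$. Both $x(t_i)$ and $\widetilde v(t_i)$ lie in the isotropic plane above $\ell_i$, so $b(x,\widetilde v)$ vanishes at $t_i$. Therefore
$$
v\mapsto\widetilde v-\frac{b(x,\widetilde v)}{y(w)}\,s
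$$
is a well defined map $\GG^0_z\to x^\perp$. The induced map $\GG^0_z\to x^\perp/\OO x$ is injective since $y(w)\neq 0$. Both bundles have rank three and the first one is ample, so the second one is ample too.
\end{proof}

We now prove (1), working over $\overline K$. By Tsen's theorem the generic fibre of $\{Q=0\}$ has a point, so it is rational and satisfies weak approximation. Every degenerate fibre has rank at least three and so has a smooth point. Hence a regular $s$ exists. The pairs $(z,w)$ of Lemma \ref{constr} form an open subset of a vector bundle over an open subset of $T^N$. This is a rational variety of dimension
$$
2N+\chi(\GG_z)=2N+(R_m-j-1)-3N=R_m-m-1.
$$
It maps to $\Sigma_m(a)$ with finite fibres. By Lemma \ref{irr} the map is dominant, and (1) follows.

In (2) the section $s$, and with it the surface $T$, is defined over $K$. Let $L/K$ be a finite extension over which $T$ is rational, and let $N$ be a large multiple of $[L:K]$. A suitable power of the Weil restriction $R_{L/K}(T_L)$ is a $K$-rational form of $T^N$. Its $K$-points are dense, and they give collections $z$ which are Galois invariant up to order. For a general such $z$ the sheaf $\GG_z$ is defined over $K$, and a general section $w$ over $K$ gives a very free $K$-point of $\Sigma_m(a)$.
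\end{proof}

\section{$\kk$-Unirational Quadric Bundles over the Plane}\label{plane}

In this section we prove Theorem \ref{bundle}. A morphism $g:\PP^1\to U$ to a smooth variety is {\it very free} if $g^*T_U$ is ample. Every smooth projective rationally connected variety contains such a curve over $\overline\kk$. We use the theorem of T.\,Graber, J.\,Harris and J.\,Starr \cite{GHS}: the total space of a fibration with rationally connected base and general fibre is rationally connected. We also use Koll\'ar's theorem in the following form.

\begin{prop}[Koll\'ar]\label{kollar}
Let $\kk$ be large, and let $U$ be a smooth quasi-projective $\kk$-variety which has a $\kk$-point and contains a very free curve over $\overline\kk$. Then there is a very free curve $g:\PP^1\to U$ defined over $\kk$. It can be chosen transversal to a given smooth divisor, with $(g(0),g(1))$ in a given dense open subset of $U\times U$, and with $g'(0)$ in a given dense open subset of the tangent bundle of $U$.
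\end{prop}

\begin{proof}
For proper $U$ the existence of $g$ is \cite[Theorem 1.4 and Remark 1.10]{KoLocal}. The proof (\cite[Theorem 3.2]{KoLocal}) smooths a comb whose teeth are the conjugates of a very free curve through a $\kk$-point, and properness is used only to find that curve. In our case very free curves cover a dense open subset of $U$, and this subset contains a $\kk$-point because $\kk$ is large.

Let $H$ be the connected component of the space of very free morphisms which contains $g$. It is smooth and has a $\kk$-point, so it is geometrically integral and $H(\kk)$ is dense. Since $H^1(g^*T_U(-2))=0$ at all points of $H$, the evaluation maps $H\times\PP^1\to U$, $H\to U\times U$ and $H\to T_U$ are smooth. So a general point of $H$ has the required properties; for transversality one applies generic smoothness to the preimage of the divisor in $H\times\PP^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bundle}]
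The $\kk$-points of $Y$ are dense. So the quadratic form defining the generic fibre is regular, nondegenerate and isotropic at some $\kk$-point of $\PP^2$. Restrict it to a constant five-dimensional subspace on which it keeps these properties. It suffices to find a zero of this subform, so we may assume that the rank is five.

Diagonalize the form, clear denominators and remove square factors. We get $\sum a_ix_i^2$, where the $a_i$ are square-free ternary forms whose degrees have the same parity. If an irreducible form divides three or more of the $a_i$, multiply all of them by it and remove squares again. After finitely many steps no three of the $a_i$ have a common factor.

Let $\Delta$ be the reduced curve $\{a_1\cdots a_5=0\}$. Let $U$ be the set of smooth points of fibres of the quadric bundle $\sum a_ix_i^2=0$ over $\PP^2\setminus\Sing\Delta$, and let $\pi:U\to\PP^2$ be the projection, which is a smooth morphism. The variety $U$ is birational to $Y$, so it has a $\kk$-point.

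Denote by $B_e\subset\Aff^{3e+3}$ the open set of triples $f$ of binary forms of degree $e$ without a common root for which $f^*a=(a_1(f),\dots,a_5(f))$ is admissible. If a curve $f:\PP^1\to\PP^2$ of degree $e$ avoids $\Sing\Delta$ and is transversal to $\Delta$, then $f\in B_e$. Its lifts to $U$ are given by the regular points of the sets $\Sigma_m(f^*a)$.

\begin{lemma}\label{start}
For some $e\ge1$ there is $f\in B_e(\kk)$ such that $\Sigma_m(f^*a)$ has a very free $\kk$-point for arbitrarily large $m$.
\end{lemma}

\begin{proof}
By Proposition \ref{sections}(1), a general line in $\PP^2$ has a lift to $U$ over $\overline\kk$ on which the relative tangent bundle of $\pi$ is ample. Since $T_{\PP^2}$ is ample, this lift is very free. By Proposition \ref{kollar} there is a very free curve $g:\PP^1\to U$ over $\kk$ which is transversal to the smooth divisor $\pi^{-1}(\Delta)$. The curve $f=\pi\circ g$ is not constant, avoids $\Sing\Delta$ and is transversal to $\Delta$. The lift $g$ is a regular $\kk$-point of some $\Sigma_{m'}(f^*a)$, and Proposition \ref{sections}(2) applies.
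\end{proof}

Fix this $e$ and put $B=B_e$. Choose $m$ as in Lemma \ref{start}, and so large that Proposition \ref{sections}(1) holds for the admissible collection over $\kk(B)$ given by the generic point of $B$. Let $M$ be the set of pairs $(f,x)$ such that $f\in B$, $x\in\Sigma_m(f^*a)$, and the differential of $Q$ at $x$ is surjective. By Lemma \ref{start} it has a $\kk$-point.

The projection $M\to B$ is smooth, so $M$ is smooth and each of its geometric components dominates $B$. The geometric generic fibre is a nonempty open subset of an irreducible unirational variety. Hence $M$ is geometrically integral, and it is rationally connected by \cite{GHS}.

Apply Proposition \ref{kollar} to a smooth projective compactification of $M$. We get a rational map $u\mapsto(f_u,x_u)$ from $\Aff^1$ to $M$, defined over $\kk$, such that the plane curves $f_0(\PP^1)$ and $f_1(\PP^1)$ are different. The map
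$$
\Aff^2\dashrightarrow\PP^2,\qquad (u,t)\mapsto f_u(t),
$$
is then dominant, and $x_u(t)$ is a nontrivial zero of the pulled back form. A smooth quadric with a point is rational. So the pull-back of $Y$ is $\kk$-rational, and it dominates $Y$.
\end{proof}

\section{$\kk$-Unirational Quartics of Dimension at Least Five}\label{quartics}

Let $X=\{F=0\}\subset\PP^n$, $n\ge5$, be a smooth quartic. We denote a point and a vector representing it by the same letter, and we write $[p^3v]$, $[p^2vw]$, etc.\ for the values of the symmetric four-linear form of $F$. The tangent space of $X$ at $p$ is $T_p=\{v:[p^3v]=0\}/\langle p\rangle$. It carries the second fundamental form $h_p(v)=[p^2v^2]$. The Gauss map of $X$ is finite, so $h_p$ is nondegenerate on a dense open subset $X^0\subset X$. We deduce Theorem \ref{main} from the following statement.

\begin{prop}\label{flex}
Let $\kk$ be any large field and let $n\ge 6$. Suppose that a line $l\not\subset X$ defined over $\kk$ cuts on $X$ a divisor $3p+q$, where $p,q\in X^0(\kk)$ may coincide, and that $h_q$ is isotropic over $\kk$. Then $X$ is $\kk$-unirational.
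\end{prop}

The proof uses the classical construction with asymptotic lines (see \cite{Segre}, \cite{CM}). Since $X$ is not assumed to be general, we have to check that the resulting map is dominant. The next three lemmas hold for $n\ge5$ and any $\kk$.

Let $Z$ be the variety of pairs $(p,l)$, where $p\in X^0$ and $l=\langle p,v\rangle$ is a tangent line with $h_p(v)=0$. The projection $\pi:Z\to X^0$ is a smooth bundle of quadrics of dimension $n-3$. On $l$ we have
$$
F(p+tv)=4[pv^3]t^3+[v^4]t^4.
$$
If $l\not\subset X$, then $l$ cuts on $X$ a divisor $3p+q$, and we put $\rho(p,l)=q$. Let $Z^0\subset Z$ be the open set where $[pv^3]\neq0$, that is, where $\rho$ is defined and $q\ne p$. For $z=(p,l)\in Z^0$ consider the linear maps
\begin{align*}
\alpha_z:T_p\to\Aff^2,&\qquad \dot p\mapsto(3[p^2q\dot p],\,[pq^2\dot p]),\\
\beta_z:T_q\to\Aff^2,&\qquad \dot q\mapsto([p^3\dot q],\,[p^2q\dot q]).
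\end{align*}

\begin{lemma}\label{tangent}
The set $Z^0$ is not empty. For $z\in Z^0$ the maps $\alpha_z$ and $\beta_z$ are surjective, and $(d\pi,d\rho)$ identifies the tangent space of $Z$ at $z$ with
$$
\{(\dot p,\dot q)\in T_p\oplus T_q:\ \alpha_z(\dot p)+\beta_z(\dot q)=0\}.
$$
In particular, $\rho$ is dominant.
\end{lemma}

\begin{proof}
In terms of the vectors $(p,v)$ the variety $Z$ is given by $[p^4]=[p^3v]=[p^2v^2]=0$. These equations have independent differentials, because $h_p$ is nondegenerate. Suppose that $[pv^3]$ vanishes on $Z$. Then $(\dot p,\dot v)=(v,0)$ is a tangent vector, and differentiating $[pv^3]$ along it gives $[v^4]=0$. So $X$ contains the quadric cone swept out by the asymptotic lines at $p$. This is a divisor of degree two on $X$, which contradicts the Lefschetz theorem.

In terms of $(p,q)$ the set $Z^0$ is given by
$$
[p^4]=[p^3q]=[p^2q^2]=[q^4]=0,\qquad [pq^3]\ne0,\qquad p\in X^0.
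$$
The form $[p^2q\,\cdot\,]$ is not zero on $T_p$, again because $h_p$ is nondegenerate. It vanishes at $q\in T_p$, while $[pq^2\,\cdot\,]$ does not. So $\alpha_z$ is surjective. The forms $[p^3\,\cdot\,]$ and $[p^2q\,\cdot\,]$ are independent and vanish at $p$, while $[q^3\,\cdot\,]$ does not. So these three forms are independent and $\beta_z$ is surjective. Hence the four equations have independent differentials, and linearizing them gives the stated tangent space.
\end{proof}

Call a subspace $\Pi\subset T_p$ {\it good} if $\alpha_z(\Pi)=\Aff^2$ for some geometric point $z\in Z^0$ over $p$. Since $\pi$ is an open map, this is an open condition on the pair $(p,\Pi)$. A general plane in a good subspace is good.

\begin{lemma}\label{crit}
Let $\varphi:\Aff^2\dashrightarrow X^0$ be a rational map over $\kk$ such that the image of $d\varphi$ at a general point is a good plane. If the quadric bundle $\varphi^*Z$ has a rational section over $\kk$, then $X$ is $\kk$-unirational.
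\end{lemma}

\begin{proof}
The variety $\varphi^*Z$ is $\kk$-rational. Let $\Pi$ be the image of $d\varphi$ at a general point $u$, and let $z\in Z^0$ lie over $\varphi(u)$. By Lemma \ref{tangent}, the differential of $\rho:\varphi^*Z\dashrightarrow X$ at $(u,z)$ has image $\beta_z^{-1}(\alpha_z(\Pi))$. For a suitable $z$ this is the whole tangent space, so the map is dominant.
\end{proof}

\begin{lemma}\label{hyper}
If $p\in\pi(Z^0)$, then all hyperplanes in $T_p$ are good, with at most one exception.
\end{lemma}

\begin{proof}
If the hyperplane $\{\xi=0\}$ is not good, then $\xi$ is a combination of the two components of $\alpha_z$ for every $z\in Z^0$ over $p$. If there were two such hyperplanes, all the forms $[p^2q\,\cdot\,]$ on $T_p$ would lie in a fixed two-dimensional space. But $q$ runs over a dense set of isotropic directions of the nondegenerate form $h_p$. So these forms span the dual of $T_p$, which has dimension $n-1>2$.
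\end{proof}

\begin{proof}[Proof of Proposition \ref{flex}]
Let $Z_2$ be the variety of pairs $(z,z')\in Z\times Z$ such that $\rho(z)$ is defined and equals $\pi(z')$. It is a smooth quadric bundle over a dense open subset of $Z$. The Fano variety $X$ is rationally connected, so $Z_2$ is rationally connected by \cite{GHS}. By assumption $Z_2$ has a $\kk$-point.

Consider a tangent vector to $Z_2$ at a point $(z,z')$ with $z\in Z^0$ and $q=\rho(z)\in\pi(Z^0)$. Let $\dot p$ be its image in $T_p$, where $p=\pi(z)$; every vector of $T_p$ arises in this way. If $\alpha_z(\dot p)\neq0$, then
\begin{equation}\label{hp}
\beta_z^{-1}\langle\alpha_z(\dot p)\rangle\subset T_q
\end{equation}
is a hyperplane. Since $\alpha_z$ is surjective, these hyperplanes fill a pencil. By Lemma \ref{hyper}, the tangent vectors for which \eqref{hp} is a good hyperplane form a dense open subset of the tangent bundle of $Z_2$.

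Apply Proposition \ref{kollar} to a smooth projective compactification of $Z_2$. We get a rational curve $t\mapsto(z(t),z'(t))$ over $\kk$ whose tangent vector at $t=0$ lies in this open subset. Let $\Gamma$ be the pull-back of $Z$ to the $t$-line by the map $t\mapsto\pi(z(t))$. It is a quadric bundle with the section $z(t)$, so it is a $\kk$-rational variety of dimension $n-2$. Let $\rho_\Gamma:\Gamma\dashrightarrow X^0$ be the map induced by $\rho$. By Lemma \ref{tangent}, the image of $d\rho_\Gamma$ at the point $(0,z(0))$ is the good hyperplane \eqref{hp}. Hence there is a dense open subset $\Gamma^0\subset\Gamma$ on which $d\rho_\Gamma$ is injective with good image. After shrinking $\Gamma^0$ we identify it with an open subset of $\Aff^{n-2}$.

The quadric bundle $\rho_\Gamma^*Z$ has the smooth $\kk$-point $(0,z(0),z'(0))$, so its $\kk$-points are dense. Choose $\nu\in\Gamma^0(\kk)$ over which the fibre has a $\kk$-point, and let $P\subset\Aff^{n-2}$ be a general $\kk$-plane through $\nu$. Then $d\rho_\Gamma(T_\nu P)$ is a good plane, and so the same is true at a general point of $P$. The restriction of $\rho_\Gamma^*Z$ to $P$ has relative dimension $n-3\ge3$ and has a smooth $\kk$-point. By Theorem \ref{bundle} it acquires a rational section after a dominant base change $\Aff^2\dashrightarrow P$. The composition $\Aff^2\dashrightarrow P\dashrightarrow X^0$ satisfies the conditions of Lemma \ref{crit}.
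\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A $\kk$-unirational variety has $\kk$-points because $\kk$ is infinite. Conversely, let $X(\kk)\neq\varnothing$. Since $\kk$ is large, $X^0$ has a $\kk$-point. At every $\kk$-point of $X^0$ the second fundamental form has $n-1$ variables and so is isotropic. Hence $Z(\kk)$ is nonempty, and therefore dense. As $\rho$ is dominant, there is $z\in Z^0(\kk)$ with $q=\rho(z)\in X^0$. The form $h_q$ is isotropic, and Proposition \ref{flex} applies.
\end{proof}

\begin{remark}
Over any large field, including $\RR$, the condition of Proposition \ref{flex} holds if a $\kk$-line cuts on $X$ a divisor $4p$ with $p\in X^0$.
\end{remark}

\begin{remark}
For each $n\ge6$ there is a number $p_0(n)$ such that every smooth quartic in $\PP^n$ over a finite field of characteristic greater than $p_0(n)$ is unirational over that field. Indeed, take an ultraproduct of counterexamples whose characteristics tend to infinity. It is a smooth quartic over a pseudo algebraically closed field of characteristic zero, so Theorem \ref{main} gives a parametrization whose differential has rank $n-1$. By \L o\'s's theorem some of the counterexamples have such a parametrization too, a contradiction.
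\end{remark}

\section{Line-Free $\kk$-Unirational Quartics}\label{examples}

Theorem \ref{main} applies to whole open sets of quartics without lines.

\begin{example}
Let $\kk$ be a finite extension of $\QQ_p$ and let $6\le n\le16$. The reduced norm of a central division algebra of degree four restricts to an anisotropic quartic form in $n$ variables. Anisotropy is a $p$-adically open condition. So among the quartics through $(1:0:\ldots:0)$ those which are smooth and have no $\kk$-point on the hyperplane $x_0=0$ form a nonempty open set. They contain no $\kk$-lines, and all of them are $\kk$-unirational.
\end{example}

Over $\QQ$ we cannot use Theorem \ref{bundle}. Following the idea of Segre \cite{Segre}, we choose instead a quartic for which the section required in Lemma \ref{crit} is visible. Real lines are excluded as in \cite{Zak}, by a hyperplane section without real points.

\begin{proof}[Proof of Theorem \ref{ex}]
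Take coordinates $x_0,x_1,x_2,x_3,y,z_1,\dots,z_{n-4}$ on $\PP^n$, and consider the quartics $X$ given by
$$
F=x_0x_3^3+x_1^4+x_2^4+x_3^4+y^4+\sum_{i=1}^{n-4}z_iK_i,
$$
where the $K_i$ are cubic forms in all the variables. Their base locus is the threefold $X\cap\{z=0\}$, whose only singular point is $(1:0:\ldots:0)$. The quartic $X$ is smooth at this point if $K_1$ does not vanish there. By Bertini's theorem $X$ is smooth for general $K_i$.

The surface $S=X\cap\{y=z=0\}$ is $\QQ$-rational, since its equation is linear in $x_0$. Let $e_y$ be the coordinate vector dual to $y$. For $p\in S$ we have $F(p+te_y)=t^4$. So if $S$ meets $X^0$, the lines $\langle p,e_y\rangle$ form a rational section of $Z$ over $S$.

We claim that for general $K_i$ the point $p=(-3:1:1:1:0:\ldots:0)\in S$ lies in $X^0$ and the tangent plane of $S$ at $p$ is good. These conditions are open in the $K_i$ and make sense whether or not $X$ is smooth away from $p$. So it suffices to check them for $K_1=x_3^2y$ and $K_i=x_3^2z_i$, $i\ge2$. Put $x_3=1$, $u_1=x_1-1$ and $u_2=x_2-1$. Then $u_1,u_2,y,z_i$ are coordinates on $T_p$, and $u_1,u_2$ are coordinates on the tangent plane of $S$. The quadratic and cubic terms of $F$ at $p$ are
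$$
f_2=6(u_1^2+u_2^2)+z_1y+\sum_{i\ge2}z_i^2,\qquad f_3=4(u_1^3+u_2^3).
$$
The form $f_2$ is proportional to $h_p$ and is nondegenerate. If $f_2(v)=0$ and $f_3(v)\ne0$, then $v$ defines a point of $Z^0$, and the components of the corresponding map $\alpha$ span the same space as the differentials of $f_2$ and $f_3$ at $v$. Take $v$ with $(u_1,u_2,y,z_1)=(1,2,-30,1)$ and with the other coordinates zero. On the tangent plane of $S$ these differentials are $12(du_1+2du_2)$ and $12(du_1+4du_2)$. They are independent, which proves the claim.

By Lemma \ref{crit}, the quartic $X$ is smooth and $\QQ$-unirational for all rational $(K_i)$ in a dense Zariski open set. For $K_i=z_i^3$ the restriction of $F$ to the hyperplane $x_0=0$ is positive definite, and this property is open in the real topology. So we can choose rational $K_i$ satisfying both conditions. Every real line has a real point on this hyperplane, so $X$ contains no real line.
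\end{proof}

\begin{remark}\label{limits}
The bound $n\ge6$ in Theorem \ref{main} comes from Proposition \ref{sections}. For a bundle of quadric surfaces the rational surface $T$ is replaced by the discriminant double cover of $\PP^1$, and the spaces of sections are fibred over its Jacobian \cite{HT}. In general they are not rationally connected, so the argument does not reach quartic fourfolds. Over a number field the variety $M$ of Section \ref{plane} is still rationally connected, but Proposition \ref{kollar} is not available. Finally, Proposition \ref{flex} says nothing about real quartics whose second fundamental form is definite at all real points.
\end{remark}

\end{document}
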